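\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thmintro}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\bK}{\mathbb{K}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\tA}{\widetilde{\mathcal{A}}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ft}{\mathfrak{t}}
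\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\coeff}{coeff}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}

\title{Stable reduction for threefolds in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
\textsc{Abstract.} Let $k$ be algebraically closed of characteristic $p>5$. We prove that a smooth canonically polarized threefold over $k(\!(t)\!)$ acquires, after a finite extension, a locally stable model with ample canonical class. Its special fiber is a stable threefold up to a finite universal homeomorphism. Neither resolution of singularities nor the MMP is assumed in dimension four: we construct the limit first, by gluing, and the total space afterwards. As an application we obtain a locally stable reduction theorem for arbitrary smooth projective threefolds.
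\end{quote}

\tableofcontents

\section{Introduction}
The compactness of the moduli spaces of stable varieties rests on \emph{stable reduction}. This says that a family of canonically polarized varieties over a punctured curve can be completed, after a finite base-change, to a family $\sX$ such that $K_\sX$ is relatively ample and $(\sX,\sX_0)$ is log canonical (lc). In characteristic $0$ one resolves the total space, makes the special fiber reduced by a base-change, and passes to the relative canonical model \cite{BCHM,Kol23b}.

In positive characteristic, the case of curves is due to Deligne and Mumford \cite{DM}. For surfaces in characteristic $p>5$, the moduli space was studied by Patakfalvi \cite{Pat}. Posva \cite{Pos} developed a gluing theory for semi-log canonical (slc) surfaces and threefolds, and used it to deduce properness from two hypotheses. One of them, the $S_2$ property of the limit, was later proved in \cite{ABP}. The other is a form of semi-stable reduction.

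For threefolds, every step of the classical argument is problematic. The total space is a fourfold, so it is not known to have a resolution. Wild base-changes are hard to control \cite{HZ,BP}. The Minimal Model Program (MMP) for fourfolds over a curve in \cite{HW,XX} assumes log resolutions. Finally, Koll\'{a}r \cite{Kol23a} showed that the special fiber of a locally stable family of threefolds need not be $S_2$, so one should only expect it to be stable after a partial normalization.

The goal of this article is to prove stable reduction for smooth threefolds in this form, unconditionally.

\subsection{Stable reduction}
We allow a boundary, which is needed for Theorem \ref{thm:any}. The main case is $n=3$ and $\Delta=0$.

\begin{thmintro}[see \S\ref{ss:proofs}]\label{thm:main}
Let $k$ be an algebraically closed field of characteristic $p>5$, and let $X$ be a smooth projective geometrically connected variety of dimension $n\in\{2,3\}$ over $k(\!(t)\!)$. Let $\Delta=\sum_i(1-\frac{1}{k_i})\Delta_i$, with integers $k_i\geq 3$, be a possibly zero divisor with geometrically snc support. Assume that $K_X+\Delta$ is ample.

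Then there are a finite extension $L$ of $k(\!(t)\!)$ and a normal projective model $(\sX,\Delta_\sX)$ of $(X_L,\Delta_L)$ over $\sO_L$ with the following properties.
\begin{enumerate}
\item The special fiber $\sX_0$ is reduced, $K_\sX+\Delta_\sX$ is an ample $\bQ$-Cartier divisor, and $(\sX,\Delta_\sX+\sX_0)$ is lc. These conditions determine the model, and they persist after every further finite base-change.
\item There are a projective slc pair $(Z,\Delta_Z)$ and a finite universal homeomorphism $Z\to\sX_0$, which is an isomorphism in codimension one, such that $K_Z+\Delta_Z$ is the pullback of $K_\sX+\Delta_\sX$.
\end{enumerate}
\end{thmintro}

\subsection{Method of proof}
We reverse the usual order of the construction. First we find the function fields of the components of the limit, then the components, then the limit $Z$, and last the total space.

\subsubsection{The function fields}
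Let $\bK$ be an algebraic closure of $k(\!(t)\!)$. Every divisorial valuation $u$ of $\bK(X)$ defines a norm $|\cdot|_u$ on pluricanonical forms. This is Temkin's K\"{a}hler seminorm \cite{Tem}, a relative of the weight function of \cite{MN}. If $\sX$ exists, its log canonical ring must be the unit ball of $\|\cdot\|=\sup_u|\cdot|_u$.

\begin{thmintro}[Theorem \ref{thm:finite}]
For $(X,\Delta)$ as in Theorem \ref{thm:main}, the norm $\|\cdot\|$ on the whole log canonical ring of $(X_\bK,\Delta_\bK)$ is the maximum of finitely many norms $|\cdot|_u$.
\end{thmintro}

This replaces both resolution and semi-stable reduction. To prove it we fiber $X$ by a pencil. Over a Gauss valuation of the base of the pencil the models have dimension $n$, so they can be resolved. We show that the relevant divisors on these resolutions have bounded complexity, independently of the base-change. Quantifier elimination for valued fields then turns boundedness into finiteness, in the spirit of \cite{HL}.

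\subsubsection{The components}
The residues at $u$ of the forms of norm at most one form a graded algebra that is stable under the Cartier operator. This property alone produces a stable pair.

\begin{thmintro}[Theorem \ref{thm:structure}]
Let $\sR$ be a birational graded subalgebra of the log canonical ring of a projective snc pair of dimension $\leq 3$ over $k$, non-zero in all large degrees and stable under the Cartier operator. Then $\sR$ is a subalgebra of full volume in the log canonical ring of a projective lc pair $(Z,B)$ with standard coefficients and $K_Z+B$ ample.
\end{thmintro}

The proof uses Siu's iteration \cite{Siu,HM}, with the Frobenius trace in place of vanishing theorems as in \cite{Sch}. It also uses a lattice point property of Okounkov bodies, which is a form of Shokurov's saturation \cite{Sho}.

\subsubsection{The limit and the total space}
A Riemann--Roch count shows that the boundary divisors of the components are paired by an involution. Posva's gluing theorem then gives $Z$. It remains to lift pluricanonical forms from $Z$. We lift their $p$-power multiples by an argument in the style of tight closure \cite{HH}, carried out in a ring that is not yet known to be Noetherian. The principle that obstructions in codimension two on a divisor vanish after Frobenius also underlies \cite{BdJ}.

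\subsection{Applications}
Theorem \ref{thm:main} gives the following statement, with no assumption on the canonical class.

\begin{thmintro}[see \S\ref{ss:proofs}]\label{thm:any}
Let $X$ be a smooth projective geometrically connected threefold over $k(\!(t)\!)$, with $k$ as above. After a finite extension, $X$ has a normal projective model $\sX$ with reduced special fiber such that $(\sX,\Delta_\sX+\sX_0)$ is lc for some horizontal boundary $\Delta_\sX$.
\end{thmintro}

It also holds over curves.

\begin{thmintro}[see \S\ref{ss:proofs}]\label{thm:curve}
Let $T$ be a smooth curve over $k$, and let $X^0\to T^0$ be a smooth projective family of canonically polarized threefolds over a dense open subset of $T$. After a finite base-change $T'\to T$, it extends to a projective family $\sX\to T'$ such that $K_\sX$ is ample over $T'$ and $(\sX,\sX_c)$ is lc for every closed point $c\in T'$.
\end{thmintro}

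We do not treat singular generic fibers, mixed characteristic or boundedness, and so we do not construct a moduli space. The restrictions $n\leq 3$ and $p>5$ come from Facts \ref{fact:res}--\ref{fact:glue}, which concern schemes of dimension at most $n$.

\section{Preliminaries}

\subsection{Conventions and notations}
The field $k$ is algebraically closed of characteristic $p>5$, and $q=p^e$ denotes a power of $p$. We follow \cite{Kol13} for singularities of pairs. \emph{Standard coefficients} are the numbers $1$ and $1-1/j$ with $j\geq 1$. We write $R(Z,M)=\bigoplus_{m\geq 0}H^0(Z,\lfloor mM\rfloor)$. Elements and ideals of graded rings are always homogeneous.

\subsection{Results that we use}

\begin{fact}[\cite{CP08,CP19,CJS}]\label{fact:res}
Log resolutions exist for integral separated excellent schemes of dimension $\leq 3$. They can be chosen projective for projective varieties over $k$, and for projective surfaces over any field.
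\end{fact}

\begin{fact}[{\cite[Corollary 1.8]{Wal}, \cite{Tan18,Tan20}}]\label{fact:lc}
Let $(Y,B)$ be a projective lc pair with $K_Y+B$ big, of dimension $\leq 3$ over $k$ or of dimension $\leq 2$ over any field. Then it has a log canonical model.
\end{fact}

\begin{fact}[\cite{Ale,HK}]\label{fact:eff}
There is an integer $m$ such that $\lfloor m(K_Y+B)\rfloor$ defines a birational map for every projective lc surface pair $(Y,B)$ over $k$ with standard coefficients and $K_Y+B$ ample.
\end{fact}

\begin{fact}[{\cite[Theorems 1 and 3, \S 3.1]{Pos}}]\label{fact:glue}
Let $(\bar Z,D+\bar\Delta)$ be a possibly disconnected projective lc pair of dimension $2$ or $3$ over $k$, with $D$ reduced and $K_{\bar Z}+D+\bar\Delta$ ample. Let $\tau$ be an involution of $(D^n,\Diff_{D^n}\bar\Delta)$ that is generically fixed point free on every component. Then $(\bar Z,D+\bar\Delta,\tau)$ is the normalization of a projective slc pair $(Z,\Delta_Z)$ with $K_Z+\Delta_Z$ ample. For $m$ even and divisible enough, a section of $m(K_{\bar Z}+D+\bar\Delta)$ descends to $Z$ if and only if its residue along $D$ is $\tau$-invariant.
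\end{fact}

\begin{fact}[\cite{Hei}]\label{fact:krull}
A Krull domain lying between a Noetherian domain of dimension $\leq 2$ and its fraction field is Noetherian.
\end{fact}

\begin{fact}[{see \cite[\S 2.1]{HHM}}]\label{fact:acvf}
An extension of algebraically closed non-trivially valued fields is elementary. Definable subsets of powers of the value group are semilinear. Definable subsets of the field are finite unions of \emph{Swiss cheeses}, that is, of balls with finitely many proper sub-balls removed. (Points and the whole field count as balls.)
\end{fact}

\subsection{The Cartier operator}
Let $\kappa$ be a function field over $k$, or over a finite extension of $k(\!(t)\!)$. Let $\omega_\kappa$ be the determinant of its module of absolute differentials. For a prime divisor $E$ on a normal model and a form $s\in\omega_\kappa^{m}$, we put
$$A_E(s)=\ord_E(s)+m.$$
If $A_E(s)\geq 0$, then $s$ has a Poincar\'{e} residue $s|_E\in\omega^m_{\kappa(E)}$, which is non-zero exactly when $A_E(s)=0$.

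We write $\dlog y=\bigwedge_i dy_i/y_i$. If $y$ is a $p$-basis, the iterated Cartier operator is
$$C^e\Big(\sum_{0\leq\alpha_i<q}f_\alpha^q\,y^\alpha\dlog y\Big)=f_0\dlog y.$$
It does not depend on $y$. It extends to $C^e\colon\omega_\kappa^{qm+1}\to\omega_\kappa^{m+1}$ by the rule $C^e(s^q\eta)=sC^e(\eta)$. Taking $y$ adapted to $E$, we get
\begin{equation}\label{eq:cartier}
A_E(C^es)\geq A_E(s)/q,\qquad (C^es)|_E=C^e(s|_E)\ \text{ if }A_E(s)\geq 0.
\end{equation}
Since $A_E$ takes integer values, it follows that $C^e$ preserves the log canonical ring of a pair with standard coefficients.

We record one computation. Let $\kappa/k$ have transcendence degree $n$, and let $P_0,\dots,P_n$ be forms of the same degree whose ratios $y_i=P_i/P_0$ are a separating transcendence basis. Put $\theta=P_0\cdots P_n\dlog y$. If $c=\sum\gamma_\beta P^\beta$ is a homogeneous polynomial of degree $q-1$, then for each $\beta$
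\begin{equation}\label{eq:theta}
C^e\big(c\,\theta\,P^{(q-1,\dots,q-1)-\beta}\big)=\gamma_\beta^{1/q}\,\theta,
\end{equation}
because the other monomials have exponents that are not all divisible by $q$. If the $P_i$ are sections of a Cartier divisor $W$ on a normal model $Y$, then $\theta$ is a section of $K_Y+(n+1)W$.

\subsection{Norms of forms}\label{ss:norms}
Let $X$ be as in Theorem \ref{thm:main}. We normalize the absolute value of $\bK$ by $\log|t|=-1$. The letter $L$ denotes a finite extension of $k(\!(t)\!)$ inside $\bK$, with uniformizer $t_L$.

A \emph{divisorial valuation} is an absolute value $u$ on $\bK(X)$, extending that of $\bK$, whose residue field $\kappa(u)$ has transcendence degree $n$ over $k$. A \emph{presentation} consists of
\begin{itemize}
\item a birational map $z=(z_0,\dots,z_n)$ from $X_\bK$ to a hypersurface $(\Phi=0)$, where $\Phi$ has coefficients in $\sO_\bK$ and non-zero reduction $\tilde\Phi$;
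\item a simple irreducible factor $\Phi_1$ of $\tilde\Phi$.
\end{itemize}
The local ring of the hypersurface over $\sO_\bK$ at the generic point of $(\Phi_1=0)$ is the ring of a divisorial valuation. Conversely, every divisorial valuation has a presentation, because its ring is local-\'{e}tale over the ring of a Gauss valuation \cite[Theorem 3.4]{KK}. All this holds over any algebraically closed valued extension of $\bK$, of any rank.

Let $y_1,\dots,y_n$ be units at $u$ whose residues form a separating transcendence basis. For $s=f(\dlog y)^m$ we set $|s|_u=|f|_u$. If $|s|_u\leq 1$, the \emph{residue} of $s$ is $\tilde s=\tilde f(\dlog\tilde y)^m$. These notions do not depend on $y$, and $|\dlog y'|_u\leq 1$ for arbitrary $y'$. The Cartier operator of $\bK(X)/\bK$ satisfies $|C^es|_u\leq|s|_u^{1/q}$ and commutes with residues.

A \emph{vertical divisor over $L$} is a component $w$ of the special fiber of a normal $\sO_L$-model of $X_L$. We identify forms on $X_L$ with absolute forms by $s\mapsto s\wedge\dlog t_L$. We then put $|s|_w=|\varpi|_w^{A_w(s)}$, where $\varpi$ is a uniformizer at $w$.

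We say that $u$ is \emph{defined over $L$} if it has a presentation over $L$. It then restricts to a vertical divisor with uniformizer $t_L$, which has the same residue field and gives the same norms and residues.

The following lemma is close to the descent results of \cite{BP}.

\begin{lemma}\label{lem:bc}
Let $w$ be a vertical divisor over $L$, and $\bar w$ an extension to $\bK(X)$. Then $|s|_w\leq|s|_{\bar w}$ for every rational pluricanonical form $s$ on $X_L$.
\end{lemma}
\begin{proof}
We may assume that $s$ has degree one and $|s|_w=1$. Let $L'/L$ be a finite normal extension over which $\bar w$ is defined, and let $O'$ be the normalization of $\sO_w\otimes\sO_{L'}$. A form has norm $<1$ at $w$ if and only if it lies in $t_L\omega_{\sO_w/\sO_L}$.

If $|s|_{\bar w}<1$, the same holds for all the extensions of $w$, as they are conjugate. Hence
$$s\in t_{L'}\,\omega_{O'/\sO_{L'}}\subseteq\omega_{\sO_w/\sO_L}\otimes t_{L'}\sO_{L'}.$$
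Since $s$ is defined over $L$, this gives $s\in t_L\omega_{\sO_w/\sO_L}$, a contradiction.
\end{proof}

\section{Cartier-stable series}
In this section $\kappa$ is a function field over $k$ of transcendence degree $n\leq 3$. We fix a subfield $\kappa_0$, equal to $k$ or to $k(x)$, over which $\kappa$ has transcendence degree $d\geq 1$. Models and divisors are taken over $\kappa_0$.

\begin{definition}
A \textbf{Cartier-stable series} is a graded $\kappa_0$-subalgebra $\sR\subseteq\bigoplus_{m\geq 0}\omega_\kappa^m$ such that:
\begin{enumerate}
\item[(C1)] $\sR_m\neq 0$ for $m\gg 0$, and every element of $\kappa$ is a ratio of two elements of $\sR$;
\item[(C2)] $\sR\subseteq R(Y_0,K_{Y_0}+\Gamma_0)$ for a regular projective model $Y_0$ and a reduced snc divisor $\Gamma_0$;
\item[(C3)] $C^e(\sR_{qm+1})\subseteq\sR_{m+1}$ for all $q$ and $m$.
\end{enumerate}
For a divisor $E$ we put $a(E)=\inf\{A_E(s)/m\mid m>0,\ s\in\sR_m\}$.
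\end{definition}

By Fact \ref{fact:res}, condition (C2) holds as soon as the elements of $\sR$ are regular on a common dense open subset of a model and satisfy $A_E\geq 0$ for all $E$.

\subsection{Okounkov bodies}
A \emph{flag} is a surjective valuation $\hat\nu\colon\kappa^\times\to\bZ^n_{\mathrm{lex}}$ over $k$ whose first $d$ coordinates, denoted $\nu$, vanish on $\kappa_0^\times$. Its first coordinate is $\ord_E$ for a divisor $E$, and we say that the flag \emph{starts with $E$}.

Elements $y_i$ whose values are the standard basis form a $p$-basis. We extend $\hat\nu$ to forms by $\hat\nu(\dlog y)=0$. Then the first coordinate of $\nu(s)$ is $A_E(s)$, and the formula for $C^e$ gives
\begin{equation}\label{eq:nu}
\hat\nu(s)=q\mu\ \text{ with }\mu\in\bZ^n\quad\Longrightarrow\quad\hat\nu(C^es)=\mu.
\end{equation}

Let $\Pi=\Pi(\sR)\subset\bR^d$ be the closure of $\bigcup_m\nu(\sR_m\setminus 0)/m$. The following facts use only (C1) and (C2); see \cite{KaKh,LM}. The set $\Pi$ is a convex body, and
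$$\dim_{\kappa_0}\sR_m=[\kappa(\nu):\kappa_0]\vol(\Pi)\,m^d+o(m^d).$$
Moreover, let $I\subseteq\sR$ be a non-zero ideal, let $\mu_j\in\bZ^n$, and let $m_j\to\infty$. Then
\begin{equation}\label{eq:semigroup}
\lim\mu_j/m_j\in\operatorname{int}(\Pi)\times\bR^{n-d}\quad\Longrightarrow\quad\mu_j\in\hat\nu(I_{m_j})\text{ for }j\gg 0.
\end{equation}

\begin{lemma}\label{lem:lattice}
Let $I\subseteq\sR$ be a non-zero ideal stable under $C$. Every lattice point in the interior of $m\Pi$ belongs to $\nu(I_{m+1})$.
\end{lemma}
\begin{proof}
Lift the point to $\mu\in\bZ^n$. Apply \eqref{eq:semigroup} to $(q\mu,qm+1)$, and then \eqref{eq:nu}.
\end{proof}

\subsection{The structure theorem}

\begin{lemma}\label{lem:siu}
Let $\eta\in\omega_\kappa^l$ satisfy $A_E(\eta)>0$ and $A_E(\eta)\geq l\min\{1,a(E)\}$ for every $E$. Then there is a form $s\neq 0$ such that $s\eta^j\in\sR$ for all $j\geq 0$.
\end{lemma}
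\begin{proof}
Choose a regular projective model $Y$ on which $\Div\eta$ is snc and the polar components of $\eta$ are disjoint \cite[2.36]{KM}. Write the polar divisor as $S_1+\dots+S_l$ with each $S_i$ reduced, and let $S$ be its support. For $E\subseteq S$ we have $a(E)\leq A_E(\eta)/l<1$.

Call $(m,\Gamma)$ \emph{good} if $H^0(mK_Y+\Gamma)\subseteq\sR_m$. Its \emph{excess} at $E$ is $m-\coeff_E\Gamma-ma(E)$. Call an ample divisor $W$ \emph{positive enough} if $R(Y,W)$ is generated in degree one and $H^1(\mathcal K_i(jW))=0$ for all $i$ and all $j\geq 1$. Here $\mathcal K_i$ is the kernel of $C\colon F_*\omega_Y(S_i)\to\omega_Y(S_i)$.

\begin{claim}
Let $(m,\Gamma)$ be good, with positive excess along $S_i$, and assume that $W=mK_Y+\Gamma$ is positive enough. Then $(m+1,\Gamma+S_i)$ is good.
\end{claim}
\begin{proof}\renewcommand{\qedsymbol}{$\lozenge$}
Since the excess is positive, for some large $r$ there is $\sigma\in\sR_{rm+1}$ with $A_E(\sigma)\leq r(m-\coeff_E\Gamma)$ for all $E\subseteq S_i$. Regard $\sigma$ as a rational section of $K_Y+S_i+rW$. Its divisor of zeros $T$ contains no component of $S_i$. For $q>r$ we have
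$$H^0(K_Y+S_i+qW-T)\subseteq\sigma\cdot H^0((q-r)W)\subseteq\sR_{qm+1}.$$

As $Y$ and $S_i$ are regular, $C^{e_0}\colon F^{e_0}_*\omega_Y(S_i-T)\to\omega_Y(S_i)$ is surjective for some $e_0$. By Serre vanishing, for $e\gg 0$ it maps the left-hand side above onto $H^0(K_Y+S_i+p^{e-e_0}W)$. Since $W$ is positive enough, $C^{e-e_0}$ maps this space onto $H^0(K_Y+S_i+W)$. We conclude by (C3).
\end{proof}

Fix $W_0$ such that $W_0+(l+1)S$ is free and $W_0+iK_Y+S_1+\dots+S_i$ is positive enough for $0\leq i\leq l$. By (C1), $\sR$ contains a multiple of $H^0(W_0+(l+1)S)$ by some form. This system has excess $\geq 0$ because it is free. So there is a good $(m,\Gamma)$ with $mK_Y+\Gamma\sim W_0$ and excess $>l$ along $S$.

Each application of the claim lowers the excess by less than one. Hence $(m+l,\Gamma+\sum S_i)$ is good, and so is $(m+l,\Gamma-\Div\eta)$. The latter is again in the class of $W_0$. Its excess at $E\subseteq S$ exceeds that of $(m,\Gamma)$ by $A_E(\eta)-la(E)\geq 0$. Thus we can iterate, and $\eta^jH^0(mK_Y+\Gamma)\subseteq\sR$ for all $j$.
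\end{proof}

\begin{theorem}\label{thm:structure}
Let $\sR$ be a Cartier-stable series. There is a projective lc pair $(Z,B)$ with function field $\kappa$ and standard coefficients such that:
\begin{enumerate}
\item $M=K_Z+B$ is ample, and $a(E)$ is the log discrepancy of $E$ for $(Z,B)$;
\item $G=R(Z,M)$ contains $\sR$, and $\Pi(G)=\Pi(\sR)$ for every flag.
\end{enumerate}
\end{theorem}
\begin{proof}
Define $G_m=\{\eta\in\omega_\kappa^m\mid A_E(\eta)\geq ma(E)\text{ for all }E\}$. Write a function that vanishes along $\Gamma_0$ as a ratio $s_0/s_1$ of elements of $\sR$. By (C2) we have $A_E(s_0)>0$ for all $E$.

\medskip
\textsc{Step 1: Truncating the conditions.} Suppose that $\eta\in\omega_\kappa^m$ satisfies $A_E(\eta)\geq m\min\{1,a(E)\}$ for all $E$. Lemma \ref{lem:siu} applies to every $s_0\eta^i$, so $\nu(\eta)/m\in\Pi(\sR)$ for every flag. Looking at the first coordinate, we get $\eta\in G$. The same argument shows that $\Pi(G)=\Pi(\sR)$.

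\medskip
\textsc{Step 2: Essential divisors.} For each $E$ choose a flag starting with $E$. Call $E$ \emph{essential} if the face of $\Pi$ on which the first coordinate equals $a(E)$ has dimension $d-1$.

Let $E$ be essential and write $a=a(E)$. For all large $m$, the interior of $m\Pi$ contains a lattice point with first coordinate $\lfloor ma\rfloor+1$. By Lemma \ref{lem:lattice} we get $\lfloor ma\rfloor+1\geq(m+1)a$. Thus the fractional part of $ma$ is at most $1-a$ for all large $m$. This forces $a=0$, or $a=1/j$ for an integer $j\geq 1$.

\medskip
\textsc{Step 3: Essential divisors suffice.} Let $\eta\in\omega_\kappa^l$ satisfy $A_E(\eta)\geq 0$ for all $E$, and $A_E(\eta)\geq la(E)$ for essential $E$. We claim that $\eta\in G$.

Replacing $\eta$ by $s_0\eta^i$ and letting $i\to\infty$, we may assume that $A_E(\eta)>0$ for all $E$. Then the set $\mathcal N$ of divisors with $A_E(\eta)<l\min\{1,a(E)\}$ is finite \cite[2.36]{KM}. It contains no essential divisor.

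For $\lambda\geq 0$, let $G^\lambda$ be the algebra of forms $s$ satisfying
$$\frac{A_E(s)}{\deg s}\geq\begin{cases}\min\{1,a(E)\}&\text{if }E\notin\mathcal N,\\ \lambda\min\{1,a(E)\}+(1-\lambda)A_E(\eta)/l&\text{if }E\in\mathcal N.\end{cases}$$
Then $\eta\in G^0$, and $G^1=G$ by Step 1. By the Brunn--Minkowski inequality, $\vol(G^\lambda)^{1/d}$ is a concave non-increasing function of $\lambda$ as long as it is positive.

If $E$ is not essential, the part of $\Pi$ below the level $a(E)+\epsilon$ has volume $o(\epsilon)$. Hence $\vol(G^{1+\epsilon})=\vol(G)-o(\epsilon)$. By concavity, $\vol(G^0)=\vol(G)$. So $\Pi(G^0)=\Pi(G)$ for every flag, and $\eta\in G$.

\medskip
\textsc{Step 4: Finitely many divisors suffice.} By Step 3, $G$ is cut out in $R(Y_0,K_{Y_0}+\Gamma_0)$ by the conditions at the essential divisors. By Step 2, such a condition is automatic unless $a(E)=1/j$ and $E$ is an lc place of $(Y_0,\Gamma_0)$. In that case $E$ is a monomial valuation, with integral weights $\alpha$, at one of the finitely many strata of $\Gamma_0$.

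If $E$ and $E'$ belong to the same stratum and $(\alpha,j)\leq(\alpha',j')$ coordinatewise, the condition at $E$ implies the condition at $E'$. By Dickson's lemma, finitely many conditions imply all the others.

So $G$ is the log canonical ring of a projective snc pair with a $\bQ$-boundary. Let $(Z,B)$ be its log canonical model (Fact \ref{fact:lc}). The prime divisors of $Z$ are essential because $M$ is ample. Hence $B$ has standard coefficients by Step 2.
\end{proof}

\subsection{Conductors}
We keep the notation of Theorem \ref{thm:structure}. Put $D=\lfloor B\rfloor$ and $G(-D)=\bigoplus_mH^0(\lfloor mM\rfloor-D)$.

\begin{proposition}\label{prop:conductor}
Assume that $\kappa_0=k$, and let $I\subseteq\sR$ be a non-zero ideal stable under $C$. Then $I$ contains an ideal $J\subseteq G(-D)$ of $G$ such that $G(-D)/J$ is supported in codimension $\geq 2$ on $Z$.
\end{proposition}
\begin{proof}
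Choose $P_0,\dots,P_n\in\sR$ of sufficiently divisible degree as in \eqref{eq:theta}, so that $\theta\in G$. Let $s\in G$. We have $\dim(G/I)_m=o(m^n)$, while the homogeneous polynomials of degree $q-1$ in the $P_i$ form a space of dimension at least $q^n/n!$. So for $q\gg 0$ one of them, $c\neq 0$, satisfies $c\,\theta s^q\in I$. By \eqref{eq:theta} we get $\theta s\in I$.

Thus $J'=\{g\in G\mid gG\subseteq I\}$ is a non-zero ideal. It is stable under $C$, since $C(g)s=C(gs^p)$. Let $E$ be a prime divisor of $Z$. By Lemma \ref{lem:lattice}, for all large $m$ there is $g\in J'_{m+1}$ with $A_E(g)=\lfloor ma(E)\rfloor+1$. This is the smallest value allowed in $G(-D)_{m+1}$. So we can take $J=J'\cap G(-D)$.
\end{proof}

\subsection{An effective bound}
We say that $\sR_m$ is \emph{generically finite} if the ratios of its elements generate a field of transcendence degree $d$ over $\kappa_0$. We consider one more condition.
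\begin{enumerate}
\item[(C4)] There is $h\in\kappa$, transcendental over $\kappa_0$, with the following property. For each $m$ there is $\epsilon>0$ such that $C^e(h^j\sR_{qm+1})\subseteq\sR_{m+1}$ whenever $0\leq j\leq\epsilon q$.
\end{enumerate}

\begin{proposition}\label{prop:effective}
There is an integer $m_0$, independent of $\kappa$, $\kappa_0$ and $\sR$, such that $\sR_{m_0}$ is generically finite for every Cartier-stable series satisfying \emph{(C4)}.
\end{proposition}
\begin{proof}
We use the following remark. If $v_1,\dots,v_r\in\bZ^r$ are linearly independent, then every translate of the simplex with vertices $0,3rv_1,\dots,3rv_r$ contains lattice points $\mu,\mu+v_1,\dots,\mu+v_r$ in its interior.

\medskip
\textsc{Step 1: Curves, and surfaces over $k$.} In these cases we do not need (C4). First, $G_m$ is generically finite for a universal $m$. For surfaces this is Fact \ref{fact:eff}. For curves, computing degrees over $H^0(\sO_Z)$, we have $\deg M\geq 1/42$ and $\lfloor mM\rfloor\geq K_Z+(m-1)M$. So $m=127$ works by Riemann--Roch.

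Now take a flag that extends a monomial valuation in $d$ algebraically independent ratios of elements of $G_m$. The remark and Lemma \ref{lem:lattice} show that $\sR_{m'}$ is generically finite for all $m'>3dm$. From now on $d\geq 2$.

\medskip
\textsc{Step 2: $D\neq 0$.} The function $h$ has a pole along a prime divisor $E$ of $Z$. Take a flag starting with $E$. For $m$ large and divisible, there is $\mu\in\bZ^n$ whose projection to $\bR^d$ lies in the relative interior of the facet of $m\Pi$ at level $ma(E)$.

For small $\epsilon>0$, the projection of $\mu-\epsilon\hat\nu(h)$ is interior to $m\Pi$. By \eqref{eq:semigroup}, we have $q\mu-\lfloor\epsilon q\rfloor\hat\nu(h)\in\hat\nu(\sR_{qm+1})$ for $q\gg 0$. Then (C4) and \eqref{eq:nu} give $\mu\in\hat\nu(\sR_{m+1})$. So $ma(E)\geq(m+1)a(E)$, that is, $E\subseteq D$.

\medskip
\textsc{Step 3: All directions but one.} By adjunction and \eqref{eq:cartier}, the residues along $E$ of the elements of $G$ form a Cartier-stable series. Step 1 applies to it. So for a universal $m_1$ there are $P_0,\dots,P_{d-1}\in G_{m_1}$ whose ratios generate a subfield $\kappa_1$ of transcendence degree $d-1$ over $\kappa_0$.

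\medskip
\textsc{Step 4: The last direction.} Some function $s/P_0^i$ with $s\in G$ is transcendental over $\kappa_1$. It has a pole along a divisor $E'$ that is trivial on $\kappa_1$. Put
$$a=a(E'),\qquad\sigma=A_{E'}(P_0)/m_1,\qquad\delta=\sigma-a>0.$$
Note that $\sigma\geq 1/m_1$. Take a flag that starts with $E'$ and continues with an extension of a monomial valuation of $\kappa_1$. The points $\nu(P_i)/m_1$ span a simplex $T\subset\Pi$ of dimension $d-1$ at level $\sigma$.

By convexity, for $0<\rho<m\delta$ the slice of $m\Pi$ at level $ma+\rho$ contains a translate of $(\rho/\delta)T$. Put $c=3dm_1$. By the remark and Lemma \ref{lem:lattice}, each integer in $[ma+c\delta,m\sigma)$ is the level of $d$ affinely independent points of $\nu(\sR_{m+1})$. If this interval contains two integers, then $\sR_{m+1}$ is generically finite. So it suffices to bound $\delta$ from below.

Every point of $\nu(\sR_{m+1})$ has level at least $(m+1)a$. Hence for $m\gg 0$ there is no integer in $[ma+c\delta,(m+1)a)$. We distinguish two cases.
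\begin{itemize}
\item If $a=1/j$ for an integer $j$, then $\delta\geq\max\{\frac1{jm_1},\frac1{m_1}-\frac1j\}\geq\frac1{2m_1^2}$.
\item Otherwise, either $a=0$, or $[ma+a/2,ma+a)$ contains an integer for infinitely many $m$. In both cases $a\leq 2c\delta$, and so $(2c+1)\delta\geq\sigma\geq 1/m_1$.
\end{itemize}
This completes the proof.
\end{proof}

\section{Finiteness of the canonical norm}

\begin{notation}
Let $(X,\Delta)$ be as in Theorem \ref{thm:main}. Choose general members $H_0,H_\infty$ of a sufficiently ample linear system, and a function $x$ with divisor $H_0-H_\infty$. Put $H=\Supp\Delta+H_\infty$ and
$$R=R(X_\bK,K_X+H),\qquad R^+=R(X_\bK,K_X+H+H_\infty).$$

A divisorial valuation $u$ restricts on $\bK(x)$ to the Gauss valuation of a closed ball $b\subset\bK$. We say that $u$ \emph{lies over $b$}. A \emph{coordinate of $b$} is a function $x_b=(x-c)/\rho$ that identifies $b$ with the unit ball. We put
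$$\|s\|=\sup_u|s|_u,\qquad\|s\|_b=\sup_{u\text{ over }b}|s|_u.$$
\end{notation}

The norm $\|\cdot\|$ is finite on $R$. Indeed, given $s\in R$, cover $X_\bK$ by finitely many complements of hypersurface sections on which $s=g\,(\dlog y)^m$ with $g$ regular. At each $u$ the affine coordinates of one of these charts have absolute value $\leq 1$, and this bounds $|g|_u$.

If $s\in R^+_m$, then $s/x^m$ has logarithmic poles along $H+H_0$. So $|s|_u/|x|_u^m$ is bounded, and $\|\cdot\|_b$ is finite on $R^+$.

\subsection{Valuations of bounded complexity}
Fix a projective embedding of $X$. Let $\sT_N$ be the set of presentations for which $\Phi$, the map $z$ and its inverse are given by polynomials of degree $\leq N$. It is a definable set, and we identify its elements with the corresponding valuations.

For $s$ in a finite-dimensional space of forms, $|s|_u$ is a definable function of $s$ and $u\in\sT_N$. To see this, write $s$ as $g_1(z)/g_2(z)$ times a power of the Poincar\'{e} residue of $dz_0\wedge\dots\wedge dz_n/\Phi$. This residue has norm one, and the polynomials $g_i$ have bounded degree. Finally, $|g_i(z)|_u$ is the maximum of $|g_i|$ on the integral points of $(\Phi=0)$ that reduce to smooth points of $(\tilde\Phi=0)$ lying on $(\Phi_1=0)$.

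In particular, the relation ``$u$ lies over $b$'' is definable.

\begin{lemma}\label{lem:bounded}
Let $V$ be a finite-dimensional space of forms of the same degree.
\begin{enumerate}
\item There is $N$ with the following property. If $n$ ratios of elements of $V$ have algebraically independent residues at a divisorial valuation $u$, then $u\in\sT_N$.
\item Given a rational map $X_\bK\dashrightarrow\bP^r_\bK$, only finitely many divisorial valuations have an $n$-dimensional center on $\bP^r_{\sO_\bK}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that $u_i\notin\sT_i$ satisfies the hypothesis for every $i$. Let $\bK^*$ be a non-principal ultrapower of $\bK$. The $u_i$ define a valuation $u^*$ on $\bK^*(X)$. The ratios define $n$ elements of this field with independent residues. So $u^*$ has a presentation $(z,\Phi,\Phi_1)$, and these residues are algebraic over the residues $\tilde z$ of $z$.

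By \L o\'{s}'s theorem, for almost all $i$ we get a presentation in a fixed $\sT_N$ such that, at $u_i$, the point $\tilde z$ lies on $(\Phi_1=0)$ and has transcendence degree $n$. Then $u_i$ is the valuation of this presentation, a contradiction.

(2) The center is one of the finitely many generic points of the special fiber of the closure of the image. For each of them, the valuation extends the Gauss valuation in $n$ fixed functions, and there are finitely many such extensions.
\end{proof}

We shall use two extensions $\bK'$ of $\bK$, both of the form $\overline{\bK(\xi)}$. In the \emph{generic} extension, $\xi$ is a unit with transcendental residue. In the \emph{infinitesimal} extension, $\log|\xi|$ is a non-zero infinitesimal. In both cases every value has a standard part in $|\bK^\times|$, denoted $\operatorname{st}$.

\begin{lemma}\label{lem:limit}
Let $u'\in\sT_N(\bK')$. Then $|f|_u=\operatorname{st}|f|_{u'}$ defines a divisorial valuation $u$ of $\bK(X)$, and $|s|_u\geq\operatorname{st}|s|_{u'}$ for every form $s$.

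Consequently, let $\sT\subseteq\sT_N$ be definable and let $s_1,\dots,s_r$ be forms or functions. If $\lambda\in\bQ^r$ lies in the closure of $\{(\log|s_i|_u)_i\mid u\in\sT\}$, then there is a divisorial $u$ with $\log|s_i|_u\geq\lambda_i$ for all $i$. If all the members of $\sT$ lie over $b$, so does $u$.
\end{lemma}
\begin{proof}
Abhyankar's inequality is an equality for $\bK'(X)/\bK$, hence also for the subextension $\bK(X)/\bK$. So on $\bK(X)$, either $u'$ is divisorial, or it has residual transcendence degree $n-1$ and takes an infinitesimal value. In both cases its coarsening $u$ is divisorial.

Write $s=f(\dlog y)^m$ with $y$ adapted to $u$. Since $|\dlog y|_{u'}\leq 1$, we get $\operatorname{st}|s|_{u'}\leq|f|_u=|s|_u$.

For the second statement, Fact \ref{fact:acvf} gives a point of $\sT$ over the infinitesimal extension whose values are infinitely close to $\lambda$.
\end{proof}

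\begin{lemma}\label{lem:determined}
Let $\|\cdot\|'$ be $\|\cdot\|$ or $\|\cdot\|_b$. Assume that on a finite-dimensional space $V$ of forms it is finite and equal to the supremum over the members of $\sT_N$ (lying over $b$, in the second case). Then on $V$ it is the maximum of finitely many divisorial valuations (lying over $b$, in the second case).
\end{lemma}
\begin{proof}
The norm is definable and takes values in $|\bK|$. Over a spherically complete algebraically closed extension of $\bK$, the norm defined by the same formula has an orthonormal basis. By Fact \ref{fact:acvf}, it has one over $\bK$.

Let $\tilde V$ be the reduction of the unit ball. Each divisorial $u$ (over $b$) defines the subspace of $\tilde V$ where $|\cdot|_u<1$. By Lemma \ref{lem:limit} the norm of each element is attained, so these subspaces have zero intersection. Finitely many of them already do.
\end{proof}

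\subsection{The norm over a ball}

\begin{proposition}\label{prop:fiber}
There is $N$ with the following property. For every closed ball $b$, the norm $\|\cdot\|_b$ on $R^+$ is the maximum of finitely many members of $\sT_N$ lying over $b$.
\end{proposition}
\begin{proof}
Let $L$ be a field over which $x_b$ is defined.

\medskip
\textsc{Step 1: The problem over $L$.} The field $L(X)$ has transcendence degree $n-1$ over $L(x)$. By Fact \ref{fact:res}, it has a proper regular model $\sY$ over the discrete valuation ring $\sO_L[x_b]_{(t_L)}$. We can choose it with a reduced snc divisor $\Gamma$ that contains the special fiber and the poles of all the elements of $R^+_L$.

The horizontal poles are logarithmic, because $(X,H+H_0)$ is lc and $x$ is a unit of $L(x)$. So if $s\in R^+_{L,m}$ has norm $\leq 1$ at the components of the special fiber, it is a section of $m(K_\sY+\Gamma)$. It then has norm $\leq 1$ at every vertical divisor over $L$ lying over $b$.

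Hence the supremum $\|\cdot\|_{b,L}$ over all these divisors is a maximum over a finite set $\Sigma_L$ of components. Take $\Sigma_L$ minimal. Then each $w\in\Sigma_L$ has a \emph{peak element} $\sigma\in R^+_L$, which satisfies $|\sigma|_w=1>|\sigma|_{w'}$ for the other $w'\in\Sigma_L$.

\medskip
\textsc{Step 2: Bounded complexity.} Fix $w\in\Sigma_L$ and put $\kappa_0=k(\tilde x_b)$. Let $\sR$ be the $\kappa_0$-span of the residues at $w$ of the unit ball of $\|\cdot\|_{b,L}$. We check (C1)--(C4).

The group $|L^\times|$ has finite index in the value group of $w$. So $R^+_L$ has elements of norm one at $w$ in all large degrees, and every unit at $w$ is a ratio of two such elements. Multiplying by powers of $\sigma$ gives (C1). Adjunction on $(\sY,\Gamma)$ gives (C2).

Choose $h\in\sO(X_L\setminus H_\infty)$ with $|h|_w=1$ whose residue is transcendental over $\kappa_0$. The space $\sR_{qm+1}$ is spanned over $\kappa_0^q$ by the residues of the forms $x_b^is$ with $0\leq i<q$ and $\|s\|_{b,L}\leq 1$. Let $j\leq\epsilon q$ with $\epsilon$ small. Then $h^jx_b^i$ has a pole of order at most $2q-2$ along $H_\infty$, so $C^e(h^jx_b^is)\in R^+_{L,m+1}$ by \eqref{eq:cartier}. Its norm at $w'\in\Sigma_L$ is at most $|h|_{w'}^{j/q}$, hence at most $1$ because $w'$ is discrete. This proves (C3) and (C4).

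By Proposition \ref{prop:effective}, there are $P_0,\dots,P_{n-1}\in R^+_{L,m_0}$ such that
\begin{equation}\label{eq:P}
\|P_i\|_{b,L}=|P_i|_w=1,\quad\text{and $x_b$ and the $P_i/P_0$ have independent residues at }w.
\end{equation}
By Lemma \ref{lem:bounded}(1), the extensions $\bar w$ of $w$ belong to $\sT_N$, with $N$ independent of $b$, $L$ and $w$.

\medskip
\textsc{Step 3: Passing to $\bK$.} Let $s\in R^+$ and let $u$ lie over $b$. If both are defined over $L$, then Lemma \ref{lem:bc} gives
\begin{equation}\label{eq:dominate}
|s|_u\leq\|s\|_{b,L}\leq\max_{w\in\Sigma_L}|s|_{\bar w}.
\end{equation}
So Lemma \ref{lem:determined} applies to $\|\cdot\|_b$ on $R^+_{m_0}$.

Let $L$ be any field over which the finitely many valuations given by that lemma are defined. Then $\|\cdot\|_b\leq\|\cdot\|_{b,L}$ in degree $m_0$. Hence the forms in \eqref{eq:P} satisfy $1\leq|P_i|_{\bar w}\leq\|P_i\|_b\leq 1$.

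Consider the rational map given by $x_b$ and an orthonormal basis of $(R^+_{m_0},\|\cdot\|_b)$. It does not depend on $L$, and we have just seen that $\bar w$ has an $n$-dimensional center for it. By Lemma \ref{lem:bounded}(2), the valuations $\bar w$ stay in a finite set as $L$ grows. We conclude by \eqref{eq:dominate}.
\end{proof}

\subsection{The global norm}
Let $R'\subset R$ be the ideal of sections that vanish along $H_\infty$. It contains the log canonical ring of $(X_\bK,\Delta_\bK)$ in positive degrees.

\begin{theorem}\label{thm:finite}
The norm $\|\cdot\|$ on $R'$ is the maximum of finitely many divisorial valuations.
\end{theorem}
\begin{proof}
By Proposition \ref{prop:fiber}, $\|\cdot\|$ is the supremum over $\sT_N$. By Lemma \ref{lem:determined}, on each $R_m$ it is a maximum over a finite set $\Sigma_m$. For $s\in R'$ with $\|s\|=1$, let $\operatorname{Max}(s)$ be the non-empty set of divisorial $u$ with $|s|_u=1$.

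\begin{claim}\label{claim:loj}
Let $g$ be an element of $R^+$ or of $\bK[x]$, with $|g|_u\leq 1$ for all $u\in\operatorname{Max}(s)$. Then $s^jg\in R'$ and $\|s^jg\|\leq 1$ for $j\gg 0$.
\end{claim}
\begin{proof}\renewcommand{\qedsymbol}{$\lozenge$}
Choose $j_0$ with $s^{j_0}g\in R'$. The closure of the set of pairs $(\alpha,\beta)=(\log|s|_u,\log|g|_u)$, for $u\in\sT_N$, is a finite union of rational polyhedra. On it $\alpha\leq 0$, and $j_0\alpha+\beta$ is bounded above. By Lemma \ref{lem:limit}, it contains no point with $\alpha=0$ and $\beta>0$. Looking at vertices and recession cones, we get $j\alpha+\beta\leq 0$ for $j\gg 0$.
\end{proof}

\begin{claim}\label{claim:classes}
Let $f\in R^+$ satisfy $\|f\|_b\leq 1$ (resp.\ $\|f\|_b<1$). For all but finitely many residue classes of $b$, every ball $b'$ in the class satisfies $\|f\|_{b'}\leq 1$ (resp.\ $\|f\|_{b'}<1$).
\end{claim}
\begin{proof}\renewcommand{\qedsymbol}{$\lozenge$}
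The union of the bad classes is definable. If there are infinitely many, then by Fact \ref{fact:acvf} all but finitely many classes are bad. So over the generic extension, the class of $x_b=\xi$ is bad. Apply Lemma \ref{lem:limit} to a member of $\sT_N(\bK')$ that witnesses this. We get a valuation $u$ over $b$ with $|f|_u>1$ (resp.\ $|f|_u\geq 1$), a contradiction.
\end{proof}

Fix $s\in R'$ with $\|s\|=1$. We shall find a member of $\operatorname{Max}(s)$ in a finite set that does not depend on $s$. We may replace $s$ by any form of norm one whose set of maxima is contained in $\operatorname{Max}(s)$.

\medskip
\textsc{Step 1: Choosing a ball.} Let $\Omega\subset\bK$ be the union of the balls $b$ with $\|s\|_b=1$. It is definable. It is bounded, because $s^jx\in R$ for $j\gg 0$. Let $b$ be the smallest closed ball containing $\Omega$. We reduce to the case $\|s\|_b=1$.

Suppose that $\|s\|_b<1$. By Claim \ref{claim:classes}, $\Omega$ meets finitely many residue classes of $b$. It meets at least two. Indeed, suppose that it is contained in the class of $x_b=0$. By minimality of $b$, the supremum of $|x_b|_u$ on $\operatorname{Max}(s)\cap\sT_N$ is $1$. Lemma \ref{lem:limit} then gives $u\in\operatorname{Max}(s)$ with $|x_b|_u\geq 1$, which is absurd.

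Choose a monic $g\in\sO_\bK[x_b]$ whose reduction vanishes at all these classes but one. By Claim \ref{claim:loj}, for $j\gg 0$ the form $s^jg$ has norm one, and its maxima are those of $s$ that lie in the remaining class. Each Swiss cheese in $\Omega$ lies in a single class, since otherwise it would meet infinitely many. So the new $\Omega$ is a union of fewer Swiss cheeses. After finitely many such steps we have $\|s\|_b=1$.

\medskip
\textsc{Step 2: A Cartier-stable series.} Take a minimal finite set of valuations computing $\|\cdot\|_b$ on $R^+$, and a member $u$ of it with $|s|_u=1$. Let $\sR$ be the $k$-algebra of residues at $u$ of the unit ball of $(R,\|\cdot\|)$. We check (C1)--(C4).

Let $f\in R^+$ satisfy $\|f\|_b=|f|_u=1$. Let $g\in\sO_\bK[x_b]$ be monic, with reduction vanishing at the classes excluded by Claim \ref{claim:classes}. Since $\Omega\subseteq b$, Claim \ref{claim:loj} shows that $s'=s^jg$ has norm one for $j\gg 0$. Increasing $j$, we have $|g|=1$ on $\operatorname{Max}(s')$, and therefore $|f|\leq 1$ there. By the same claim, $\|s'^if\|=|s'^if|_u=1$ for $i\gg 0$. One $s'$ works for finitely many $f$ at once. Using a peak element for $u$ as in Proposition \ref{prop:fiber}, we get (C1).

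The elements of $\sR$ are regular on a common open set. Indeed, take a smooth affine model of an open subset of $X\setminus H$ whose special fiber is irreducible and defines $u$; forms of norm $\leq 1$ are regular on it. Moreover, let $f\in R_L$ have norm $\leq 1$, with $u$ defined over $L$. Then $A_w(f)\geq 0$ for all vertical $w$ by Lemma \ref{lem:bc}, and for all horizontal $w$ because $(X,H)$ is lc. By the easy direction of adjunction \cite[4.8]{Kol13}, $A_E(\tilde f)\geq 0$ for all $E$. This gives (C2).

Choose $h\in\sO(X_\bK\setminus H_\infty)$ with $|h|_u=1$ and transcendental residue, and fix $m$. On $R_{m+1}$ the norms $\|\cdot\|$ and $|\cdot|_u$ come from lattices over some $\sO_L$, so they have a common orthogonal basis. Hence there is $\delta>0$ with the following property: every $f\in R_{m+1}$ with $|f|_u\leq 1$ and $\|f\|\leq 1+\delta$ has the same residue as a form of norm $\leq 1$.

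Now let $f\in R_{qm+1}$ have norm $\leq 1$, and let $j\leq\epsilon q$ with $\epsilon$ small. Then $C^e(h^jf)\in R_{m+1}$, because the pole of $h^j$ has order $<q$. Its norm is at most $\max_{w\in\Sigma_{m+1}}|h|_w^{j/q}\leq 1+\delta$. This gives (C3) and (C4).

\medskip
\textsc{Step 3: Conclusion.} By Proposition \ref{prop:effective}, $\sR_{m_0}$ is generically finite. So $u$ has an $n$-dimensional center for the map given by an orthonormal basis of $(R_{m_0},\|\cdot\|)$. By Lemma \ref{lem:bounded}(2), there are finitely many such $u$.
\end{proof}

\section{Gluing the stable limit}

\begin{notation}\label{not:A}
Let $\Sigma$ be a minimal finite set of divisorial valuations computing $\|\cdot\|$ on the log canonical ring of $(X_\bK,\Delta_\bK)$. Fix $L$ over which they are defined, and from now on write $t$ for $t_L$. Put
$$\sA=\{s\in R(X_L,K_X+\Delta)\mid\|s\|\leq 1\},\qquad\tA=\sA/t\sA.$$
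The ring $\sA$ is a Krull domain, being cut out in a normal Noetherian domain by finitely many discrete valuations. Each $\sA_m$ is a lattice, and the formation of $\sA$ commutes with finite extensions of $L$.
\end{notation}

For $u\in\Sigma$, the residues of $\sA$ at $u$ form a Cartier-stable series $\sR_u$. Indeed, (C1) follows from the minimality of $\Sigma$, (C2) is checked as in Theorem \ref{thm:finite}, and (C3) follows from \eqref{eq:cartier}.

Let $(\bar Z,B)$ be the disjoint union of the pairs given by Theorem \ref{thm:structure}. Write
$$M=K_{\bar Z}+B,\qquad D=\lfloor B\rfloor,\qquad\bar\Delta=B-D,\qquad\bar G=R(\bar Z,M).$$
Then $\tA\subseteq\bar G$. The elements of $\tA$ whose residues vanish at all $u'\neq u$ form a non-zero ideal of $\sR_u$ that is stable under $C$. By Proposition \ref{prop:conductor}, $\tA$ therefore contains an ideal $J$ of $\bar G$ that agrees with $\bar G(-D)$ in codimension one.

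For a component $E$ of $D$, let $\fp_E\subset\tA$ be the prime ideal of forms with zero residue along $E$. Let $\kappa(\fp_E)\subseteq\kappa(E)$ be the field of ratios of $\tA/\fp_E$. The next lemma says that every component of $D$ is glued to something.

\begin{lemma}\label{lem:branch}
If $\kappa(\fp_E)=\kappa(E)$, then $\fp_E=\fp_{E'}$ for another component $E'$ of $D$.
\end{lemma}
\begin{proof}
Suppose not, and write $\fp=\fp_E$. Let $\fq_E\subset\bar G$ be the ideal of $E$. The module $\fq_E/J$ is supported on the other components of $D$ and in codimension $\geq 2$. Comparing transcendence degrees, we see that no minimal prime of its support contracts into $\fp$. So there is $s\in\tA\setminus\fp$ with $s\fq_E\subseteq\tA$. Since $\kappa(\fp)=\kappa(E)$, it follows that the homogeneous localization $\tA_{(\fp)}$ equals the discrete valuation ring $\sO_{\bar Z,E}$.

Let $O=\sA_{(\fp)}$. It is a local Krull domain with fraction field $L(X)$, and $O/t=\sO_{\bar Z,E}$. Choose $y,z_1,\dots,z_{n-1}\in O$ lifting a uniformizer and a separating transcendence basis of $\kappa(E)$. Then $O$ contains the discrete valuation ring $\sO_L[z]_{(t)}$, over which $L(X)$ has transcendence degree one. So $O$ is Noetherian by Fact \ref{fact:krull}. Hence it is regular, with completion $\kappa(E)[\![t,y]\!]$.

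The derivations $\partial_y$ and $\partial_{z_i}$ of $L(X)/L$ extend to derivations of this completion, so they preserve $O$. Therefore $dy\wedge dz$ generates the relative canonical sheaf at every height one prime of $O$.

Now take $s\in\sA_m\setminus\fp$ with $m$ divisible. On $\Spec O$, the function $s/(dy\wedge dz)^m$ has divisor $-m\Delta$. Reducing modulo $t$, we see that $-\ord_E(\tilde s)/m$ is a sum of coefficients of $\Delta$, possibly empty or with repetitions. It equals $1$ because $s\notin\fp$. This is impossible, as the coefficients lie in $(1/2,1)$.
\end{proof}

\begin{theorem}\label{thm:limit}
The pair $(\bar Z,D+\bar\Delta)$ is the normalization of a projective slc pair $(Z,\Delta_Z)$ with $K_Z+\Delta_Z$ ample. There is $r>0$ such that, for $m$ divisible by $r$, the space $G_m=H^0(Z,m(K_Z+\Delta_Z))$ contains $\tA_m$ and
$$\dim G_m/\tA_m=O(m^{n-2}).$$
\end{theorem}
\begin{proof}
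Let $r$ be sufficiently divisible, and put $[m]=m^{n-1}/(n-1)!$.

\medskip
\textsc{Step 1: Riemann--Roch.} Put $\delta=\Delta\cdot(K_X+\Delta)^{n-1}$ and $\bar\delta=\bar\Delta\cdot M^{n-1}$. Since $J\subseteq\tA\subseteq\bar G$, we have $M^n=(K_X+\Delta)^n=:v$. Let $m\equiv 0$ (upper signs) or $m\equiv 1$ (lower signs) modulo $r$. Up to $O(m^{n-2})$, we have
\begin{align*}
\dim\tA_m&=v\,m^n/n!-\tfrac12(v\mp\delta)\,[m],\\
\dim\bar G(-D)_m&=v\,m^n/n!-\tfrac12(v\mp\bar\delta+D\cdot M^{n-1})\,[m].
\end{align*}
The kernel of the residue map along $D$ on $\tA$ lies between $J$ and $\bar G(-D)$. So its image satisfies
\begin{equation}\label{eq:RR}
\dim(\tA|_D)_m=\tfrac12\big(D\cdot M^{n-1}\pm(\delta-\bar\delta)\big)[m]+O(m^{n-2}).
\end{equation}

\medskip
\textsc{Step 2: The involution.} Put $d_E=[\kappa(E):\kappa(\fp_E)]\leq\infty$. Multiplying by elements that are linearly independent over $\kappa(\fp_E)$, we can embed any finite number $i\leq d_E$ of copies of $\tA/\fp_E$ into $R(E^n,M)$, up to a shift of degrees. Hence
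\begin{equation}\label{eq:upper}
\limsup_m\frac{\dim(\tA/\fp_E)_m}{[m]}\leq\frac{E\cdot M^{n-1}}{d_E}.
\end{equation}

By Lemma \ref{lem:branch}, the sum of the $d_E$ over the components with a given prime $\fp_E$ is at least $2$. So $\limsup\dim(\tA|_D)_m/[m]\leq\frac12D\cdot M^{n-1}$. Comparing with both signs in \eqref{eq:RR}, we find that $\delta=\bar\delta$ and that equality holds everywhere.

Thus each of these sums is $2$, and \eqref{eq:upper} is an equality with a limit along $m\equiv 0,1$. In particular $(\tA/\fp_E)_m\neq 0$ for all large $m$. Each $\kappa(\fp_E)$ is either the function field of two components, or a subfield of index two in the function field of one component. As $p\neq 2$, this defines a birational involution $\tau$ of $D$ that is generically fixed point free on every component.

\medskip
\textsc{Step 3: Residues are invariant.} Fix $E$. For $s\in\tA_m\setminus\fp_E$, the function $\tau^*(s|_D)/(s|_D)$ on $E$ depends only on $m$, and it is multiplicative in $m$. So it equals $\lambda^m$ for some $\lambda\in\kappa(E)^\times$.

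The Cartier operator commutes with $\tau^*$. Hence $C((\lambda-\lambda^p)s|_E)=0$ for all $s\in\tA_{pm+1}$. For large $m$ these residues span $\omega_{\kappa(E)}^{pm+1}$ over $\kappa(E)^p$, because $\kappa(E)/\kappa(\fp_E)$ is finite separable. So $\lambda^p=\lambda$. Therefore $s|_D$ is $\tau$-invariant whenever $p-1$ divides $\deg s$.

\medskip
\textsc{Step 4: $\tau$ preserves the different.} Let $F$ be a divisor over $E^n$. We claim that the infimum of $A_F(s|_E)/\deg s$ over $s\in\tA$ is the log discrepancy of $F$ for $(D^n,\Diff_{D^n}\bar\Delta)$. Otherwise all the sections in $(\tA/\fp_E)_m$ would vanish along $F$ to order at least $\epsilon m$, for some $\epsilon>0$. As $M$ is ample, such sections form a series of volume $<E\cdot M^{n-1}$. So \eqref{eq:upper} would be strict.

By Step 3, $\tau$ is therefore crepant. Since $K_{D^n}+\Diff_{D^n}\bar\Delta$ is ample, $\tau$ is an automorphism of the pair $(D^n,\Diff_{D^n}\bar\Delta)$.

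Now Fact \ref{fact:glue} gives $(Z,\Delta_Z)$, and $\tA_m\subseteq G_m$ for $m$ divisible enough. The invariant sections of $mM$ on $D^n$ form a space of dimension $\frac12D\cdot M^{n-1}[m]+O(m^{n-2})$. So the last assertion follows from \eqref{eq:RR}.
\end{proof}

\section{Construction of the total space}

\subsection{Lifting Frobenius powers}
We keep the notation of the previous section, and put $G=\bigoplus_{r|m}G_m$. Here $C$ denotes the absolute Cartier operator of $L(X)$, which preserves $\sA$ by \eqref{eq:cartier}.

\begin{theorem}\label{thm:lift}
For every $s\in G_m$ with $m>0$, some power $s^{p^i}$ belongs to $\tA$.
\end{theorem}
\begin{proof}
The elements $\tilde g\in\tA_j$ with $\tilde gs\in\tA$ form a subspace of codimension $O(j^{n-2})$ in $G_j$. For large $j$ they do not all vanish on a given subvariety of dimension $\geq n-1$. So we can choose two of them, $\tilde g$ and $\tilde g'$, that vanish on no component of $Z$ and have no common divisor of zeros. Since $Z$ is $S_2$, the element $\tilde g'$ is a non-zero-divisor on $G/\tilde g^qG$ for all $q$.

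Lift $\tilde g$, $\tilde g'$ and $\tilde gs$ to $g,g',f\in\sA$. Then $|g|_u=1$ for all $u\in\Sigma$, and $g'f\in(t,g)$. Consider the ideal
$$\ft=\{c\in\sA\mid cf^Q\in(t^Q,g^Q)\text{ for every power $Q$ of }p\}.$$
It is stable under $C$.

\medskip
\textsc{Step 1: $\ft\neq 0$.} Let $j$ be divisible by $r$. In degree $j$, the $\tilde g'$-power torsion of $\tA/\tilde g^q\tA$ maps to zero in $G/\tilde g^qG$. So it embeds in $(G/\tA)_{j-q\deg g}$, and has dimension $O(j^{n-2})$.

The module $\sA/(t^q,g^q)$ is an iterated extension of $q$ copies of $\tA/\tilde g^q\tA$. Hence its $g'$-power torsion has length $O(qj^{n-2})$ in degree $j$. This torsion contains $f^q$.

Choose $P_0,\dots,P_n\in\sA$, of the same degree divisible by $r$, whose ratios form a separating transcendence basis of $L(X)/L$. Let $\theta\in\sA$ be as in \eqref{eq:theta}. Fix $Q$ and let $q\to\infty$. The homogeneous polynomials $c$ of degree $q-1$ in the $P_i$ form a free $\sO_L$-module of rank at least $q^n/n!$. The classes of the $cf^{Qq}$ modulo $(t^{Qq},g^{Qq})$ lie in a module of length $O(q^{n-1})$. So some $c$ having a unit coefficient satisfies
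$$cf^{Qq}\in(t^{Qq},g^{Qq}).$$

Formula \eqref{eq:theta} holds for the absolute Cartier operator, with $\gamma_\beta^{1/q}$ replaced by $C^e(\gamma_\beta\dlog t)/\dlog t$. This is a unit if $\gamma_\beta$ is. We obtain $\theta f^Q\in(t^Q,g^Q)$. Thus $\theta\in\ft$.

\medskip
\textsc{Step 2: Two uniform constants.} The pair $(X_L,\Delta_L)$ is snc with coefficients $<1$, hence strongly $F$-regular. So $C^e(\theta\,\cdot)$ is a surjection of sheaves onto $\sO(m_1(K_X+\Delta))$ for a fixed large $e$ and all $m_1$ divisible by $r$. By Serre vanishing, $\ft[1/t]$ contains $\sA_{m_1}[1/t]$ when $m_1$ is also large.

Fix such an $m_1$, divisible by $\deg g$, with $m_1(K_X+\Delta)$ very ample. Choose generators $x_1,\dots,x_\rho$ of $\sA_{m_1}$, with $x_1$ a power of $g$. There is $c_1$ such that
\begin{equation}\label{eq:c1}
t^{c_1}x_i\in\ft\quad\text{for all }i.
\end{equation}

Let $\sY$ be the normalization of $\Proj\sO_L[x_1,\dots,x_\rho]$. By Lemma \ref{lem:bc}, the elements of $\sA$ have norm $\leq 1$ at the finitely many components of the special fiber of $\sY$. So there is $c_0$ such that, for all $j$ and all $y\in\sA_{jm_1}$, the form $t^{c_0j}y$ is a section of $\sO_\sY(j)$. It is then integral over $\sO_L[x_1,\dots,x_\rho]$.

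Divide a homogeneous equation of integral dependence by a power of $y$. We see that $t^{c_0}$ is integral over the ideal $(x_1,\dots,x_\rho)$ of $\sO_L[x_1,\dots,x_\rho,y^{\pm1}]$. With $c_2=(\rho+1)c_0$, it follows that in this ring
\begin{equation}\label{eq:c2}
t^{c_2q}\in(x_1^q,\dots,x_\rho^q)\quad\text{for }q\gg 0.
\end{equation}
The constant $c_2$ does not depend on $y$.

\medskip
\textsc{Step 3: The lift.} Fix $Q>c_1+2c_2$. By \eqref{eq:c1}, there are $b_i\in\sA$ with
$$t^{c_1}x_if^Q\equiv g^Qb_i\pmod{t^Q}.$$
As $\tilde g$ is a non-zero-divisor, we have $x_jb_i-x_ib_j=t^Qz_{ij}$ with $z_{ij}\in\sA$. Let $S\subseteq\sA$ be the $\sO_L$-algebra generated by the $x_i$, the $b_i$ and the $z_{ij}$. Take $q\gg 0$.

By \eqref{eq:c2}, on each member of a finite affine cover of $\Proj S$ we can write $t^{c_2q}=\sum_iv_ix_i^q$. Put $\beta=\sum_iv_ib_i^q$, a local section of $\sO(Qqm)$. Then
$$x_j^q\beta\equiv t^{c_2q}b_j^q\pmod{t^{Qq}}\quad\text{for all }j.$$
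Using \eqref{eq:c2} again, we see that these local sections agree modulo $t^{(Q-c_2)q}$ on overlaps.

For $j\gg 0$ we have $H^1(\Proj S,\sO(j))=0$ and $H^0(\Proj S,\sO(j))=S_j$. So there is $b\in S_{Qqm}$ with $x_1^qb\equiv t^{c_2q}b_1^q$ modulo $t^{(Q-c_2)q}S$. Multiplying by $g^{Qq}$, we get
$$x_1^q\big(g^{Qq}b-t^{(c_1+c_2)q}f^{Qq}\big)\in t^{(Q-c_2)q}\sA.$$
The forms $x_1$ and $g$ have norm one at every $u\in\Sigma$, and $Q-c_2>c_1+c_2$. Hence $t^{-(c_1+c_2)q}b$ has norm $\leq 1$ at every $u\in\Sigma$, with residue $s^{Qq}$. So it belongs to $\sA$ and lifts $s^{Qq}$.
\end{proof}

\subsection{Proofs of the main theorems}\label{ss:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:lift}, the finitely generated algebra $\bar G$ is integral over $\tA$. So $\tA$ is finitely generated, by the Artin--Tate lemma. By Nakayama's lemma in each degree, $\sA$ is a finitely generated $\sO_L$-algebra. Put $\sX=\Proj\sA$.

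This is a normal projective model of $X_L$. Its special fiber $\Proj\tA$ is reduced, and its components correspond to the members of $\Sigma$. For divisible $m$, the sheaves $\sO_\sX(m)$ and $\omega_{\sX/\sO_L}^{[m]}(m\Delta_\sX)$ agree in codimension one. So $K_\sX+\Delta_\sX$ is $\bQ$-Cartier and ample.

The sheaf $\sO_\sX(m)$ is generated by forms $s\in\sA_m$. They satisfy $A_w(s)\geq 0$ for every vertical divisor $w$ by Lemma \ref{lem:bc}, and for every horizontal one because $(X,\Delta)$ is lc. This says that $(\sX,\Delta_\sX+\sX_0)$ is lc.

Since the formation of $\sA$ commutes with finite extensions of $L$, the same holds after any finite base-change. For any model with these properties, the log canonical ring consists of the forms with $|s|_w\leq 1$ for all vertical $w$. So it equals $\sA$, which gives uniqueness. This proves (1).

The inclusions $\tA_m\subseteq G_m$ define a finite morphism $Z\to\sX_0$ that is compatible with the log canonical divisors. It is a universal homeomorphism by Theorem \ref{thm:lift}, and an isomorphism in codimension one by Theorem \ref{thm:limit}. This proves (2).
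\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:any}]
Apply Theorem \ref{thm:main} with $\Delta=\frac23H$, where $H$ is a smooth and sufficiently ample divisor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curve}]
Apply Theorem \ref{thm:main} at each point of $T\setminus T^0$. By Krasner's lemma and a Frobenius base-change, there is a finite normal extension $k(T')$ of $k(T)$ whose completions contain the resulting fields $L$. The lattices $\sA_m$ then extend the relative canonical algebra of the pulled-back family to a graded $\sO_{T'}$-algebra. Finite generation descends from the completions, and so do the properties in Theorem \ref{thm:main}(1). The relative $\Proj$ of this algebra is the required family.
\end{proof}

\end{document}
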